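# Unlikely intersections in characteristic $p$: ordinary abelian varieties and their families

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the analogue of the Zilber–Pink conjecture, for subvarieties of any dimension, in every ordinary abelian variety of characteristic $p$ that has no factor defined over a finite field. We also prove the analogue of the relative Manin–Mumford conjecture for ordinary abelian schemes, and Masser's conjecture on curves in tori. The proofs combine an Ax–Schanuel inequality for $p$-adic logarithms, a linear independence theorem for Serre–Tate coordinates, and a rescaling by unbounded powers of Frobenius.

**Contents.** 1. Introduction. 2. Logarithms. 3. Serre–Tate coordinates. 4. Levels. 5. Unlikely intersections.

## 1. Introduction

This text deals with unlikely intersections over fields of positive characteristic. Its starting point is Poineau's work on Berkovich spaces over $\mathbf Z$ [Poi1], applied in [Poi2] to the conjecture of Bogomolov, Fu and Tschinkel on torsion points of pairs of elliptic curves [BFT]. In characteristic zero, that conjecture is one consequence of the general principle formulated by Zilber [Zil] and Pink [Pin].

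Spaces over $\mathbf Z$ also have fibres of characteristic $p$. There the principle fails as stated, since every point over a finite field is torsion. We show that, for ordinary abelian varieties, finite fields and Frobenius are the only obstructions.

### 1.1. Statement of the results

Let $k=\overline{\mathbf F}_p$ and let $K$ be an algebraically closed extension of $k$. A subvariety $X$ of an abelian variety is not expected to meet an algebraic subgroup of codimension greater than $\dim X$. The Zilber–Pink conjecture predicts that all such intersections together are not Zariski dense in $X$, unless $X$ lies in a proper algebraic subgroup.

**Theorem A** (*infra* Theorem 5.3). *Let $A$ be an ordinary abelian variety over $K$, with no nonzero isogeny factor defined over $k$. Let $X\subset A$ be a subvariety contained in no proper algebraic subgroup. Then the points of $X$ lying in algebraic subgroups of codimension greater than $\dim X$ are not Zariski dense in $X$.*

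The other usual form of the conjecture, the finiteness of optimal subvarieties, follows (Corollary 5.4).

We now let the abelian variety move. By an *ordinary family* we mean a variety $X$ over $K$, an abelian scheme $\mathcal A\to X$ and a section $\sigma$, such that the geometric generic fibre is ordinary and $\sigma$ lies in none of its proper algebraic subgroups. We say that *a quotient of the family descends to $k$* if there is a nonzero homomorphism $f$ from that fibre to an abelian variety $G'$ such that $(G',f(\sigma))$ is defined over a subfield of $\overline{K(X)}$ linearly disjoint from $K$ over $k$. In other words, after a finite cover, this quotient is pulled back from a family over $k$ by a dominant map.

**Theorem B** (*infra* Theorem 5.6). *Let $(X,\mathcal A,\sigma)$ be an ordinary family of relative dimension $g$, no quotient of which descends to $k$. If the points at which $\sigma$ is torsion are Zariski dense in $X$, then $\dim X\ge g$.*

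Torsion of every order is allowed, including powers of $p$. The first case is the analogue of a theorem of Masser and Zannier [MZ].

**Corollary C.** *Let $p$ be odd, and let $a,b\in K\setminus\{0,1\}$ be distinct and not both in $k$. There are only finitely many $\lambda\in K\setminus\{0,1\}$ such that the points of abscissae $a$ and $b$ on $y^2=x(x-1)(x-\lambda)$ are both torsion.*

The method also gives the statement of Bogomolov, Fu and Tschinkel in characteristic $p$.

**Corollary D.** *There is a constant $c(p)$ with the following property. Let $E_1,E_2$ be elliptic curves over $K$ and let $\pi_i\colon E_i\to\mathbf P^1$ be quotient maps by $\pm1$. Assume that these two covers of $\mathbf P^1$ are not isomorphic, and are not both defined over $k$ in a common coordinate. Then*
$$\#\big(\pi_1(E_{1,\mathrm{tors}})\cap\pi_2(E_{2,\mathrm{tors}})\big)\le c(p).$$

Pink's conjecture for families allows arbitrary subgroups of the fibres, and then a second obstruction appears. Take a family of relative dimension at least $3$ over a curve $Y$, all defined over $k$, and form its square over $Y\times Y$. At the points $(P,P^{(q)})$, where $q$ is a power of $p$, the section lies on the graph of a Frobenius isogeny. Every failure of the conjecture involves such a Frobenius relation between fibres.

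**Theorem E** (*infra* Theorem 5.2). *Let $(X,\mathcal A,\sigma)$ be an ordinary family. Assume, as one may after a finite cover, that $\mathcal A$ is isogenous to a product of abelian schemes $\mathcal B_i$ with geometrically simple generic fibres. Let $(P_n)$ be a generic sequence in $X(K)$ such that $\sigma(P_n)$ lies in an algebraic subgroup of codimension greater than $\dim X$ in its fibre. Then, for some $i,i'$ and along a subsequence, there are powers $q_n\to\infty$ of $p$ and isogenies $\mathcal B_{i,P_n}^{(q_n)}\to\mathcal B_{i',P_n}$ of bounded degree.*

Finally, we prove a conjecture of Masser, who established it for $n=3$ [Mas2].

**Theorem F** (*infra* Theorem 5.7). *Let $X\subset\mathbf G_m^n$ be a curve over $K$ on which any two multiplicatively independent monomials are algebraically independent over $\mathbf F_p$. Then only finitely many points of $X$ satisfy two independent multiplicative relations.*

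In characteristic zero, the abelian Zilber–Pink conjecture was proved for curves over $\overline{\mathbf Q}$ by Habegger and Pila [HP], and reduced to $\overline{\mathbf Q}$ by Barroero and Dill [BD]. A proof over $\overline{\mathbf Q}$ in all dimensions is announced in [OAI]. The relative Manin–Mumford conjecture is a theorem of Gao and Habegger [GH].

In characteristic $p$, the fundamental results are Hrushovski's Mordell–Lang theorem [Hru], the Manin–Mumford theorem [PR, Sca], and the geometric Bogomolov theorem of Xie and Yuan [XY]. The last was recently made uniform by Lin, Lu and Yap [LLY]. Uniform bounds of the type of Corollary D are within the scope of their work, and we include it as an illustration. To our knowledge, Theorems A, B, E and F are new.

Our proofs are not effective, and they leave the non-ordinary case open.

### 1.2. Strategy of the proof of Theorem A

The $p$-adic completion of the multiplicative group of a separably closed field serves as a space of logarithms. A point of an ordinary abelian variety of dimension $g$ has $g$ such logarithms. They are defined up to the Serre–Tate coordinates of the variety, which play the role of periods. A point in a subgroup of codimension $\rho$ gives $\rho$ linear relations between its logarithms and the periods.

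We pass to an ultrapower of $K$, where a generic sequence of such points becomes a single generic point. An Ax–Schanuel inequality bounds the number of its relations by a transcendence degree, once the relations that hold identically are discarded. We then show that no relation holds identically.

The main difficulty is that the points may be more and more inseparable. Their logarithms then have very different sizes, and the relations become trivial in the limit. We split the limit point according to these sizes and rescale each piece by a power of Frobenius. This plays a role similar to that of the flow in [Poi1]. It does not increase the total transcendence degree, and the absence of factors over $k$ keeps the rescaled pieces independent.

Several ideas come from earlier work.

- Theorem 2.1 is modelled on [Ax]. Other results of this kind in characteristic $p$ are in [AMP, Kow], and our argument is close to those used for linear equations in multiplicative groups [Mas1].
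- Serre–Tate theory was applied to Diophantine questions by Voloch [Vol], and linear conditions on its coordinates were studied by Chai [Cha]. Ziegler [Zie] approached Mordell–Lang through formal groups, and Ambrosi [Amb] used overconvergence to study $p$-divisibility of points.
- Deducing uniformity from Ax's theorem by compactness goes back to Zilber [Zil].

The deepest external input is D'Addezio's theorem on $F$-isocrystals [DA], used in Proposition 3.5.

### 1.3. Organization of the text

Section 2 introduces logarithms and proves the Ax–Schanuel inequality. Section 3 proves the linear independence of the logarithms of a point modulo periods. Section 4 sets up the rescaling and derives the main inequality. Section 5 contains the proofs of the results above.

### Conventions

Varieties are irreducible. We write $E_s$ for a separable closure of a field $E$, $\operatorname{Gal}(E)$ for its absolute Galois group, and $N_{\mathbf Q}=N\otimes\mathbf Q$. A field is *finitely generated* if it is so over $\mathbf F_p$. *Factors* of abelian varieties are taken up to isogeny. If abelian varieties are defined over an algebraically closed subfield, so are their abelian subvarieties and the homomorphisms between them.

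Let $G$ be an abelian variety over an algebraically closed field $L$, and let $x\in G(L)$. We say that $x$ *generates* $G$ if $f(x)$ is non-torsion for every nonzero homomorphism $f\colon G\to G'$. Given an algebraically closed $C\subset L$, we say that $x$ is *free over $C$* if it generates $G$ and, in addition, $f(x)\notin G'(C)$ whenever $f\neq0$ and $G'$ is defined over $C$.

## 2. Logarithms

In this section we define logarithms (Section 2.1), bound their linear relations (Section 2.2), and determine which of them are constant (Section 2.3).

### 2.1. Definitions

For a field $E$ of characteristic $p$, put
$$U(E):=\varprojlim_m E_s^\times/(E_s^\times)^{p^m}.$$
We write this group additively and denote by $\log\colon E_s^\times\to U(E)$ the natural map. It is a complete torsion-free $\mathbf Z_p$-module, with reduction $E_s^\times/(E_s^\times)^{p^m}$ modulo $p^m$. It vanishes if $E$ is perfect. Hilbert's theorem 90 gives
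$$U(E)^{\operatorname{Gal}(E)}=\varprojlim_m E^\times/(E^\times)^{p^m}.\tag{2.1}$$

For a separable extension $E'/E$, the map $U(E)\to U(E')$ is injective, even modulo $p$. If $E'^{p^a}\subset E\subset E'$, it is an isomorphism after tensoring with $\mathbf Q$. Hence it is injective for every finitely generated extension. For an algebraically closed field $L$, we may therefore put
$$\mathcal V(L):=\bigcup_{E\subset L\text{ finitely generated}}U(E)_{\mathbf Q}.$$

### 2.2. An Ax–Schanuel inequality

**Theorem 2.1.** *Let $\mathbb F$ be a separably closed field and $C=\bigcap_m\mathbb F^{p^m}$. Let $E\subset\mathbb F$ be a finitely generated extension of $C$ of transcendence degree $v$, containing $\delta$ elements that are $p$-independent in $\mathbb F$. Then the kernel of $U(E)\to U(\mathbb F)$ has rank at most $v-\delta$.*

*Proof.* Replace $E$ by its separable closure in $\mathbb F$ and put $E_j=E\cap\mathbb F^{p^j}$. Since $E^{p^j}\subset E_j\subset E$, we have $[E_j:E_j^p]=p^v$. The $p^j$-th powers of the $\delta$ given elements show that $[E_j:E_{j+1}]\ge p^\delta$. Thus
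$$[E_{j+1}:E_j^p]\le p^{v-\delta}.\tag{2.2}$$

The kernel is closed and saturated, so it suffices to show that its image in $U(E)/p$ has at most $p^{v-\delta}$ elements. Suppose that it contains $w_1,\dots,w_r$, distinct modulo $p$, with $r>p^{v-\delta}$.

Let $w_{\alpha,l}\in E^\times$ represent $w_\alpha$ modulo $p^l$. Then $w_{\alpha,l}\in E_l$. For $l>j$, the $E_j^p$-line
$$\ell_{\alpha,j}:=E_j^p\,w_{\alpha,l}\subset E_{j+1}$$
does not depend on $l$, because $E^{p^l}\subset E_j^p$. We have $\ell_{\alpha,j+1}\subset\ell_{\alpha,j}$.

Let $R_j\subset\mathbb F^r$ be the $\mathbb F$-span of the vectors $(c_\alpha)\in\prod_\alpha\ell_{\alpha,j}$ with $\sum c_\alpha=0$. It is nonzero by (2.2). The $R_j$ decrease, so they equal a fixed space $R\ne0$ for large $j$. This space is defined over every $\mathbb F^{p^j}$, so its reduced echelon basis has entries in $C$.

Take a nonzero vector of $R$ with minimal support. It is proportional to a vector of $C^r$. For large $j$, it is also proportional to a vector of $\prod_\alpha\ell_{\alpha,j}$. Its support contains two indices $\alpha\ne\beta$, and for $l>j$ we get
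$$w_{\alpha,l}/w_{\beta,l}\in C^\times (E_j^\times)^p\subset(E^\times)^p.$$
This contradicts the choice of the $w_\alpha$. ∎

### 2.3. Constant logarithms

All fields in this section lie in a common algebraically closed field $L$.

**Lemma 2.2.** *Let $E$ be finitely generated and $C$ algebraically closed. The kernel of $U(E)_{\mathbf Q}\to U(EC)_{\mathbf Q}$ is $U(E)_{\mathbf Q}\cap\mathcal V(C)$. If $E$ and $C$ are linearly disjoint over $C_0=E\cap C$, it equals $U(C_0)_{\mathbf Q}$.*

*Proof.* Elements of $\mathcal V(C)$ are killed because $C$ is perfect. After enlarging $E$, we may assume linear disjointness. Replace $E$ and $C_0$ by their separable closures.

Let $w\in U(E)$ be in the kernel, with representatives $w_m$. Then $w_m\in CE^{p^m}\cap E=C_0E^{p^m}$. Extend a $p$-basis $(c_i)$ of $C_0$ to one of $E$. The derivations dual to the added elements kill $w_m$, and the derivations $\partial/\partial c_i$ preserve $C_0E^{p^m}$. Hence the form $dw_m/w_m$, which does not depend on $m\geq1$, is a combination of the $dc_i$ with coefficients in $\bigcap_mC_0E^{p^m}=C_0$.

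This form is closed and fixed by the Cartier operator, so it equals $dc/c$ for some $c\in C_0^\times$. Thus $w=\log c+pw'$, with $w'$ again in the kernel. Iterating gives $w\in U(C_0)$. ∎

**Lemma 2.3.** *For algebraically closed $L_1,L_2$, we have $\mathcal V(L_1)\cap\mathcal V(L_2)=\mathcal V(L_1\cap L_2)$.*

*Proof.* We use a standard argument on fields of definition. We may assume that $L_1,L_2$ have finite transcendence degree and that $L$ is uncountable. Let $w$ lie in the intersection, and choose a tuple $t$ with $w\in U(\mathbf F_p(t))_{\mathbf Q}$.

The group generated by $\operatorname{Aut}(L/L_1)$ and $\operatorname{Aut}(L/L_2)$ fixes $w$. We may thus replace $t$ by an element of its orbit with maximal transcendence degree over $L_1L_2$. An automorphism over $L_i$ can make $t$ independent of $L_1L_2$ over $L_i$, so by maximality $t$ is already independent. The locus of $t$ over $\overline{L_1L_2}$ is therefore defined over both $L_i$, hence over $L_0=L_1\cap L_2$.

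It follows that $L_1(t)/L_0(t)$ is separable. Since $w$ vanishes in $U(L_1(t))_{\mathbf Q}$, it vanishes in $U(L_0(t))_{\mathbf Q}$. Lemma 2.2 concludes. ∎

## 3. Serre–Tate coordinates

We define the logarithms of a point and the periods of an abelian variety (Section 3.1), and study spaces of periods (Section 3.2). We then prove that logarithms are independent modulo periods (Sections 3.3 and 3.4).

### 3.1. Definitions

Let $G$ be an ordinary abelian variety of dimension $g$ over a separably closed field $E$. Let $T_pG$ be the Tate module of $G(\overline E)$, let $V_pG=(T_pG)_{\mathbf Q}$, and let
$$\Lambda(G):=\operatorname{Hom}(G[p^\infty]^0,\mu_{p^\infty})\simeq T_pG^\vee .$$
Both $T_pG$ and $\Lambda(G)$ are free of rank $g$ over $\mathbf Z_p$.

A *lift* of $x\in G(E)$ is a sequence $\tilde x=(x_m)$ in $G(\overline E)$ with $x_0=x$ and $px_{m+1}=x_m$. The connected component of $[p^m]^{-1}(x)$ containing $x_m$ is a torsor under $G[p^m]^0$. It is trivial exactly when $x_m\in G(E)$. Pushing it out by $\chi\in\Lambda(G)$ gives a class in $H^1(E,\mu_{p^m})=E^\times/(E^\times)^{p^m}$. These classes define
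$$q(\tilde x,\chi)\in U(E).$$

The pairing is additive in $\tilde x$ and $\mathbf Z_p$-linear in $\chi$. It commutes with field extensions and automorphisms, and $q(f\tilde x,\chi)=q(\tilde x,f^*\chi)$ for homomorphisms $f$. For lifts of $0$, it is the pairing of Serre and Tate [Kat].

Over an algebraically closed field $L$, we compute $q$ over a finitely generated field of definition, and regard it as taking values in $\mathcal V(L)$. Let $\mathcal Q(G)$ be the $\mathbf Q_p$-span of $q(T_pG,\Lambda(G))$. It is invariant under isogeny, and is the sum of the spaces $\mathcal Q(B)$ over the simple factors $B$ of $G$.

**Lemma 3.1.** *If $x$ lies in an algebraic subgroup of codimension $\rho$, the space of $\chi\in\Lambda(G)_{\mathbf Q}$ with $q(\tilde x,\chi)\in\mathcal Q(G)$ has dimension at least $\rho$.*

*Proof.* There is a surjection $f\colon G\to G'$ with $\dim G'=\rho$ and $f(x)=0$. For $\chi'\in\Lambda(G')$, we have $q(\tilde x,f^*\chi')=q(f\tilde x,\chi')\in\mathcal Q(G')\subset\mathcal Q(G)$. ∎

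### 3.2. Pure spaces

At a closed point with residue field of cardinality $N$, we say that an eigenvalue of the arithmetic Frobenius has *weight* $i$ if it is algebraic with all complex absolute values equal to $N^{i/2}$.

**Definition 3.2.** Let $E$ be finitely generated. A subspace $\mathcal Q\subset U(E)_{\mathbf Q}$ is *pure over $E$* if there are a normal variety $S$ over $\mathbf F_p$ with function field $E$, a lisse $\mathbf Z_p$-sheaf $\mathcal L$ on $S$, and compatible maps of étale sheaves
$$\mathcal L/p^m\longrightarrow\mathcal O^\times/(\mathcal O^\times)^{p^m},$$
such that:

1. the generic stalk of $\mathcal L_{\mathbf Q}$ maps onto $\mathcal Q$;
2. $\mathcal L_{\mathbf Q}$ is semisimple, and all its Frobenius eigenvalues have weight $2$.

A space is *pure* if it is pure over some $E$.

By normality, sections of $\mathcal O^\times/(\mathcal O^\times)^{p^m}$ are determined at the generic point. So we may, and shall, divide $\mathcal L$ by the kernel in (1). The sheaf and its maps are then determined by $\mathcal Q$, up to isogeny. Purity is preserved by enlarging $E$, by finite sums, and by passing to Galois-stable subspaces.

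The space $\mathcal Q(G)$ is pure. Indeed, the construction of $q$ works for an ordinary abelian scheme, with $\mathcal L=T_pG\otimes\Lambda(G)$, and commutes with base change. Both factors have weight $1$, and they are rationally semisimple by Proposition 3.5 below.

**Lemma 3.3.** *A pure space contained in $\mathcal V(L')$, with $L'$ algebraically closed, is pure over a finitely generated subfield of $L'$.*

*Proof.* Choose a finitely generated $E'\subset L'$ with $\mathcal Q\subset U(E')_{\mathbf Q}$. Enlarging $E'$ and $E$, we may assume that $E/E'$ is regular, and that it comes from a morphism $S\to S'$ whose generic fibre has a rational point.

The map $\operatorname{Gal}(E)\to\operatorname{Gal}(E')$ is onto, so $\mathcal Q$ is a semisimple $\operatorname{Gal}(E')$-submodule of $U(E')_{\mathbf Q}$. It defines a sheaf with maps on $\operatorname{Spec}E'$. Its pull-back to the generic fibre of $S\to S'$ agrees with $\mathcal L$ up to isogeny, since the generic stalks agree. The rational point spreads to a section over an open subset of $S'$. Pulling $\mathcal L$ back along this section gives the required sheaf. ∎

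**Lemma 3.4.** *Let $C$ be algebraically closed and let $\mathcal Q$ be pure over $E$. The invariants of $\Delta=\operatorname{Gal}(EC)$ in $\mathcal Q$ are $\mathcal Q\cap\mathcal V(C)$. Consequently, if finitely many pure spaces each meet $\mathcal V(C)$ trivially, so does their sum.*

*Proof.* Elements of $\mathcal V(C)$ are invariant. For the converse, enlarge $E$ so that it is linearly disjoint from $C$ over $C_0=E\cap C$. We may then assume $C=\overline{C_0}$, so that $\Delta$ is normal in $\operatorname{Gal}(E)$.

Let $Y$ be a normal projective model of $EC/C$. After a finite extension of $C_0$, both $Y$ and its Picard variety are defined over $C_0$. By (2.1), there is a $\operatorname{Gal}(E)$-equivariant exact sequence
$$0\to T_p\operatorname{Cl}(Y)\to U(EC)^\Delta\to\varprojlim\operatorname{Div}(Y)/p^m,$$
where $\operatorname{Div}$ and $\operatorname{Cl}$ refer to Weil divisors. By the Néron–Severi theorem, the first term is the Tate module of the Picard variety.

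Choose a Frobenius element at a general closed point of $S$. It has weight $1$ on the first term. On the last term its eigenvalues are roots of unity, since prime divisors have finite orbits. It has weight $2$ on $\mathcal Q^\Delta$. Hence $\mathcal Q^\Delta$ vanishes in $U(EC)_{\mathbf Q}$, and Lemma 2.2 applies.

For the last assertion, choose a common field $E$ as above. Each space is semisimple under the normal subgroup $\Delta$ and has no invariants. The same then holds for their sum. ∎

### 3.3. Idempotents

We use the following results. Let $\mathcal G$ be an ordinary abelian scheme over a smooth variety over a finite field, with generic fibre $G$. Let $\mathcal M$ be the contravariant Dieudonné $F$-isocrystal of its dual.

- The object $\mathcal M$ is overconvergent [Ét], and is semisimple as an overconvergent $F$-isocrystal (see [DA, §5.1]).
- Its endomorphism algebra is $\operatorname{End}(G)\otimes\mathbf Q_p$ ([dJ1] and [dJ2, Theorem 2.6]).
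- Let $\mathcal N\subset\mathcal M$ be a convergent sub-$F$-isocrystal. The smallest overconvergent subobject containing $\mathcal N$ has the same subobject of minimal slope as $\mathcal N$ ([DA, Theorem 4.1.3], extending [Tsu]).

**Proposition 3.5.** *Let $G$ be an ordinary abelian variety over a finitely generated field $E$, and let $W\subset\Lambda(G)_{\mathbf Q}$ be a Galois-stable subspace. There is an idempotent $\varepsilon\in\operatorname{End}(G)\otimes\mathbf Q_p$ such that $W=\varepsilon^*\Lambda(G)_{\mathbf Q}$, and such that $\varepsilon$ kills every $b\in V_pG$ with $q(b,W)=0$. In particular, $\Lambda(G)_{\mathbf Q}$ and $V_pG$ are semisimple.*

*Proof.* Spread $G$ to an ordinary abelian scheme $\mathcal G$ over a smooth base. Let $\Theta^0\subset\mathcal G[p^\infty]^0$ be the $p$-divisible subgroup annihilated by $W$, and let $N=\{b: q(b,W)=0\}$.

By the definition of $q$, the connected–étale sequence of $\mathcal G[p^\infty]/\Theta^0$ splits over the étale subgroup given by $N$, at least over $E_s$. The splitting is unique, so it descends to $E$, and it extends to the base by normality. We obtain a $p$-divisible subgroup $\Theta\subset\mathcal G[p^\infty]$ with connected part $\Theta^0$ and étale part given by $N$.

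The group $\Theta$ defines a subobject $\mathcal N\subset\mathcal M$, whose slope-zero part corresponds to $\Theta^0$. The smallest overconvergent subobject containing $\mathcal N$ has the same slope-zero part. By semisimplicity, it is the kernel of an idempotent $\varepsilon\in\operatorname{End}(G)\otimes\mathbf Q_p$. Then $\varepsilon N=0$ and $\varepsilon^*\Lambda(G)_{\mathbf Q}=W$.

The kernel of $\varepsilon^*$ is a stable complement to $W$, and a polarization identifies $V_pG$ with $\Lambda(G)_{\mathbf Q}$. ∎

### 3.4. Linear independence

**Theorem 3.6.** *Let $C\subset L$ be algebraically closed fields. Let $G$ be an ordinary abelian variety over $L$, let $x\in G(L)$ be free over $C$, and let $\mathcal Q\subset\mathcal V(L)$ be pure. For every lift $\tilde x$, the map*
$$\Lambda(G)_{\mathbf Q}\longrightarrow\mathcal V(L)/(\mathcal Q+\mathcal V(C)),\qquad\chi\longmapsto q(\tilde x,\chi),$$
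*is injective.*

*Proof.* We may assume that $\mathcal Q\supset\mathcal Q(G)$, and that $G=G_0\times G_1$, where $G_0$ is defined over $C$ and $G_1$ has no factor defined over $C$.

Choose a finitely generated field $E$ over which $G$, $x$ and all endomorphisms are defined and $\mathcal Q$ is pure, and which is linearly disjoint from $C$ over $C_0=E\cap C$. We take $G_0$ to be defined over $C_0$. By Lemma 2.2, we may assume $C=\overline{C_0}$. Put $\Gamma=\operatorname{Gal}(E)$ and $\Delta=\operatorname{Gal}(EC)$.

Let $W$ be the kernel. It is $\Gamma$-stable, because $\gamma\tilde x-\tilde x\in T_pG$ for $\gamma\in\Gamma$. Let $\varepsilon=\varepsilon_0+\varepsilon_1$ be the idempotent of Proposition 3.5, with $\varepsilon_i\in\operatorname{End}(G_i)\otimes\mathbf Q_p$. We must show that both terms vanish.

*Step 1: removing the periods.* Put $O=\operatorname{End}(G)$. The map $f\mapsto f(x)$ is injective on $O$. Let $\mathbf T$ be the $p$-adic completion of the group of all lifts of points of $Ox$. We have an exact sequence
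$$0\to T_pG\to\mathbf T\to O\otimes\mathbf Z_p\to0$$
of modules over $O\otimes\mathbf Z_p$ and $\Gamma$, with trivial $\Gamma$-action on the right. The pairing $q$ extends to $\mathbf T$ by continuity.

Let $\Phi\in\Gamma$ be a Frobenius element at a general closed point. It has weight $1$ on $V_pG$, so there is a $\Phi$-fixed element $z\in\tilde x+V_pG$. Modulo $U(C_0)_{\mathbf Q}$, the space $q(z,W)$ has weight $1$ and lies in the image of $\mathcal Q$, which has weight $2$. Therefore
$$q(z,W)\subset U(C_0)_{\mathbf Q}.\tag{3.1}$$

*Step 2: $\varepsilon_0=0$.* Let $\chi\in\varepsilon_0^*\Lambda(G)_{\mathbf Q}$, and let $x'$ be the component of $x$ in $G_0$. By (3.1), $q(\tilde x',\chi)\in\mathcal V(C)$. The same holds for the conjugates of $\tilde x'$ over $C$, in any larger field.

By freeness, the locus of $x'$ over $C$ lies in no translate of a proper abelian subvariety. So a sum of enough independent conjugates is a generic point $\eta$ of $G_0$ over $C$, and $q(\tilde\eta,\chi)=0$ in $U(C(\eta))_{\mathbf Q}$.

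On the other hand, the generic fibre of $[p]$ is reduced, and stays reduced over $C(\eta)_s$. Every $\mu_p$-torsor that is a quotient of one of its components is then reduced, hence nontrivial. Thus $q(\tilde\eta,\cdot)$ is injective modulo $p$, and $\chi=0$.

*Step 3: $\varepsilon_1=0$.* Suppose that $\varepsilon_1\ne0$, and put $z'=\varepsilon_1z$. The span of $\Gamma z'$ is $\mathbf Q_pz'\oplus N$ for some $\Gamma$-stable $N\subset\varepsilon_1V_pG$. By (3.1), $q$ defines a $\Delta$-equivariant map
$$\mathbf Q_pz'\oplus N\longrightarrow\operatorname{Hom}\big(\Lambda(G)_{\mathbf Q},U(C_0)_{\mathbf Q}\big).$$
It is injective on $N$ by Proposition 3.5. The target is a semisimple $\Delta$-module, since $\Delta$ is normal in $\Gamma$ and acts trivially on $U(C_0)$. So the source retracts $\Delta$-equivariantly onto $N$, and $z'+N$ contains a $\Delta$-fixed element.

Multiply this element by a power $p^a$ to obtain $z''\in\mathbf T$. Then $q(z'',\cdot)$ vanishes in $U(EC)$. For each $m$, choose an actual lift $\tilde y\equiv z''\pmod{p^m\mathbf T}$ of a point $f_m(x)$, where $f_m\in O$ and $f_m\equiv p^a\varepsilon_1\pmod{p^m}$.

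The point $y_m$ is rational over $(EC)_s$, because its torsor is trivial. It is fixed by $\Delta$, because $p^m\mathbf T\cap T_pG=p^mT_pG$. Hence $f_m(x)\in p^mG(EC)$.

The group $G_1(EC)$ is finitely generated by the Lang–Néron theorem. Projecting to it and letting $m$ grow, we get $\varepsilon_1x=0$ in $G_1(EC)\otimes\mathbf Q_p$. But $f\mapsto f(x)$ stays injective after tensoring with $\mathbf Q_p$. This is a contradiction. ∎

## 4. Levels

We now pass to an ultrapower and sort its elements by their degree of inseparability (Section 4.1). We then rescale logarithms (Section 4.2) and prove the main inequality (Section 4.3).

### 4.1. The ultrapower

Choose a transcendence basis $(u_i)$ of $K/k$, and let $F$ be the separable closure of $k((u_i)_i)$ in $K$. Let $\varphi$ be the automorphism $z\mapsto z^p$ of $K$. The fields $\varphi^jF$, for $j\in\mathbf Z$, have union $K$ and intersection $k$.

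Fix a non-principal ultrafilter on $\mathbf N$. Let $\mathbb K,\mathbb F,\Bbbk$ be the ultrapowers of $K,F,k$, and denote other ultrapowers by a star. An abelian variety with a point over $\mathbb K$ is the ultraproduct of a sequence $(G_n,x_n)$ over $K$. Homomorphisms over $\mathbb K$ are understood in the usual algebraic sense. In particular, an isogeny over $\mathbb K$ comes from isogenies of bounded degree.

Every $j\in{}^*\mathbf Z$ defines an automorphism $\varphi^j$ of $\mathbb K$. Put
$$D=\bigcup_{m\in\mathbf N}\varphi^{-m}\mathbb F,\qquad C=\bigcap_{m\in\mathbf N}\varphi^m\mathbb F,\qquad D_j=\varphi^jD,\qquad C_j=\varphi^jC.$$
These fields are algebraically closed and contain $\Bbbk$. They depend only on the class of $j$ in the ordered group ${}^*\mathbf Z/\mathbf Z$. If $j<j'$ in this group, then $D_{j'}\subset C_j$.

The $u_i$ are $p$-independent in $\mathbb F$, hence algebraically independent over $C$. Thus $K\subset D$, and $K$ is linearly disjoint from $C$ over $k$.

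Every $z\in\mathbb K\setminus\Bbbk$ lies in $D_j\setminus C_j$ for a unique $j\in{}^*\mathbf Z/\mathbf Z$, called its *level*. Elements of distinct levels are algebraically independent.

**Definition 4.1.** Let $M\subset\mathbb K$ be algebraically closed of finite transcendence degree. Let $\operatorname{gr}_jM\subset D$ be the algebraic closure of $C\cdot\varphi^{-j}(M\cap D_j)$. Let $M^\flat\subset D$ be the algebraic closure of the compositum of all the $\operatorname{gr}_jM$.

The elements of $M$ have finitely many levels $j_1<\dots<j_r$, and $\operatorname{gr}_jM=C$ for all other $j$. Put $M_s=M\cap D_{j_s}$ and $M_{r+1}=M\cap\Bbbk$, so that $M\cap C_{j_s}=M_{s+1}$. Since $C_{j_s}\supset M_{s+1}\Bbbk$, we have
$$\operatorname{trdeg}(M^\flat/C)\le\sum_s\operatorname{trdeg}(\operatorname{gr}_{j_s}M/C)\le\operatorname{trdeg}(M\Bbbk/\Bbbk).\tag{4.1}$$
Also, $(\varphi^jM)^\flat=M^\flat$ for every $j$.

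By [XY, Proposition 3.2], an abelian variety that is defined up to isogeny over two algebraically closed subfields of finite transcendence degree is so over their intersection. Hence every abelian variety $B$ over $\mathbb K$ has a smallest algebraically closed field of definition up to isogeny. We denote it by $M(B)$.

**Lemma 4.2.** *If $B$ is isogenous to $\varphi^jB$ for some $j\notin\mathbf Z$, then $M(B)\subset\Bbbk$.*

*Proof.* The finite set of levels of $M(B)$ is invariant under a nonzero translation of an ordered group, so it is empty. ∎

### 4.2. Rescaling logarithms

Put $\mathcal U=U(F)_{\mathbf Q}$. Every finitely generated subfield of $K$ lies in some $\varphi^jF$, so there is a natural map $\mathcal V(K)\to\mathcal U$. The automorphism $\varphi$ acts on $\mathcal U$ as multiplication by $p$.

An element of ${}^*\mathcal U$ is *finite* if it lies in $p^{-m}\,{}^*U(F)$ for some $m\in\mathbf N$. Reducing modulo the standard powers of $p$ assigns to it a *standard part* in $U(\mathbb F)_{\mathbf Q}$. There is also a natural map $\mathcal V(D)\to U(\mathbb F)_{\mathbf Q}$.

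**Lemma 4.3.** *Let $L\subset D$ be an algebraically closed field containing $C$ and $u_1,\dots,u_\delta$. Let $\lambda_1,\dots,\lambda_N\in{}^*\mathcal U$ be finite, with standard parts the images of $w_1,\dots,w_N\in\mathcal V(L)$. Suppose that the $\lambda_i$ satisfy $\rho$ independent ${}^*\mathbf Q_p$-linear relations, and that the $\mathbf Q_p$-linear relations between the $w_i$ modulo $\mathcal V(C)$ form a space of dimension $\nu$. Then*
$$\rho-\nu\le\operatorname{trdeg}(L/C)-\delta.$$

*Proof.* Normalize the relations to have coefficients in ${}^*\mathbf Z_p$ and a maximal minor equal to $1$. Their standard parts are $\rho$ independent relations between the images of the $w_i$ in $U(\mathbb F)_{\mathbf Q}$.

Choose a finitely generated $E\subset L$ with $w_i\in U(E)_{\mathbf Q}$, and $m$ with $E\subset\varphi^{-m}\mathbb F$. Adjoin $u_1^{1/p^m},\dots,u_\delta^{1/p^m}$ to $E$. By Lemma 2.2, the kernel of $U(EC)\to U(\varphi^{-m}\mathbb F)$ has rank at least $\rho-\nu$. Apply Theorem 2.1. ∎

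Let $\mathcal Q$ be pure over $E\subset\mathbb K$, with data $(S,\mathcal L)$. The inclusion $E\subset\mathbb K$ is the ultraproduct of points $P_n\in S(K)$. The stalks give maps $(\mathcal L_{P_n})_{\mathbf Q}\to\mathcal U$. We denote by $\langle\mathcal Q\rangle\subset{}^*\mathcal U$ the ultraproduct of their images. It does not depend on $E$ or $S$, and has the following properties.

- It is compatible with sums, and $\langle\mathcal Q(G)\rangle$ is the ultraproduct of the images of the $\mathcal Q(G_n)$.
- It vanishes if $E\subset\Bbbk$, because $k$ is perfect.
- We have $\langle\varphi^j\mathcal Q\rangle=\langle\mathcal Q\rangle$ for $j\in{}^*\mathbf Z$, because $\varphi^j$ acts on ${}^*\mathcal U$ as a scalar.
- If $E\subset D$, it is spanned by finite elements whose standard parts are the images of a basis of $\mathcal Q$. To see this, take bases of the stalks and use that each $\mathcal L/p^m$ is finite étale.

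**Proposition 4.4.** *Let $M$ be as in Definition 4.1, and let $\mathcal Q\subset\mathcal V(M)$ be pure. There is a pure space $\mathcal Q^\flat\subset\mathcal V(M^\flat)$ such that $\langle\mathcal Q^\flat\rangle=\langle\mathcal Q\rangle$ and $\mathcal Q^\flat\cap\mathcal V(C)=0$.*

*Proof.* By Lemma 3.3, $\mathcal Q$ is pure over some $E\subset M$. Enlarge $E$ so that each $M_s$ is algebraic over $E\cap M_s$. The spaces $\mathcal Q\cap\mathcal V(M_s)$ are then Galois-stable. Choose stable complements
$$\mathcal Q\cap\mathcal V(M_s)=\mathcal Q_s\oplus\big(\mathcal Q\cap\mathcal V(M_{s+1})\big).$$
They are pure, and $\mathcal Q_s\cap\mathcal V(C_{j_s})=0$ by Lemma 2.3. By Lemma 3.3, $\langle\mathcal Q\cap\mathcal V(M_{r+1})\rangle=0$. Put
$$\mathcal Q^\flat=\sum_{s=1}^r\varphi^{-j_s}\mathcal Q_s.$$
Then $\langle\mathcal Q^\flat\rangle=\langle\mathcal Q\rangle$. Each summand meets $\mathcal V(C)$ trivially, hence so does the sum, by Lemma 3.4. ∎

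### 4.3. The main inequality

**Theorem 4.5.** *Let $L\subset D$ be an algebraically closed field containing $C$ and $u_1,\dots,u_\delta$. Let $H$ be an ordinary abelian variety over $L$, and let $y\in H(L)$ be free over $C$. Assume that $M(B)^\flat\subset L$ for every simple factor $B$ of $H$. If $y_n$ lies in an algebraic subgroup of $H_n$ of codimension at least $\rho$ for almost all $n$, then*
$$\rho\le\operatorname{trdeg}(L/C)-\delta.$$

*Proof.* Apply Proposition 4.4 to each $\mathcal Q(B)\subset\mathcal V(M(B))$ and take the sum. By Lemma 3.4, we get a pure space $\mathcal Q^\flat\subset\mathcal V(L)$ with $\langle\mathcal Q^\flat\rangle=\langle\mathcal Q(H)\rangle$ and $\mathcal Q^\flat\cap\mathcal V(C)=0$.

Choose lifts $\tilde y_n$ and bases $(\chi_{i,n})_i$ of $\Lambda(H_n)$. They define a lift $\tilde y$ and a basis $(\chi_i)$ of $\Lambda(H)$. For fixed $m$, the torsors defining $q$ commute with ultraproducts. Thus the elements $(q(\tilde y_n,\chi_{i,n}))_n$ of ${}^*\mathcal U$ are finite, with standard parts the images of the $q(\tilde y,\chi_i)$.

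Add to them finite generators of $\langle\mathcal Q^\flat\rangle$ corresponding to a basis of $\mathcal Q^\flat$. By Lemma 3.1, the resulting family satisfies $\rho$ independent ${}^*\mathbf Q_p$-linear relations. By Theorem 3.6, the corresponding family in $\mathcal V(L)$ is independent modulo $\mathcal V(C)$. Apply Lemma 4.3 with $\nu=0$. ∎

## 5. Unlikely intersections

We prove Theorems A and E in Section 5.1, Theorem B in Section 5.2, the two corollaries in Section 5.3, and Theorem F in Section 5.4.

Let $(X,\mathcal A,\sigma)$ be an ordinary family and put $e=\dim X$. After renumbering the $u_i$, it is defined over $K_0=\overline{k(u_1,\dots,u_\delta)}$ for some $\delta$. We call a sequence $(P_n)$ *generic* if every proper closed subset of $X$ defined over $K_0$ contains only finitely many of its terms. Since $K_0$ is countable, every Zariski dense set contains such a sequence.

A generic sequence defines a point $P\in X(\mathbb K)$. The field $M=\overline{K_0(P)}$ is an algebraic closure of $K_0(X)$, so
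$$\operatorname{trdeg}(M\Bbbk/\Bbbk)\le e+\delta.\tag{5.1}$$
The point $x=\sigma(P)$ generates $G=\mathcal A_P$.

### 5.1. Subgroups of large codimension

**Lemma 5.1.** *Let $M$ be any field as in Definition 4.1, and let $x\in G(M)$ generate an abelian variety $G$ over $M$. There is an isogeny $G\to G^{1}\times\dots\times G^{r+1}$, sending $x$ to $(x^{1},\dots,x^{r+1})$, such that $(G^{s},x^{s})$ is defined over $M_s$, and $x^{s}$ is free over $C_{j_s}$ for $s\le r$.*

*Proof.* Consider the surjections $f\colon G\to G'$ such that $(G',f(x))$ is defined over $C_{j_1}$, and choose one with $\dim G'$ maximal. Since $G'$ is a factor of $G$, we have $M(G')\subset M\cap C_{j_1}=M_2$. After an isogeny, $G'$ is defined over $M_2$. Then $f(x)$ is rational over both $M$ and $C_{j_1}$, hence over $M_2$.

Complete $f$ to an isogeny $G\to G^{1}\times G'$ over $M$. By maximality, the component $x^{1}$ is free over $C_{j_1}$. Continue with $(G',f(x))$ over $M_2$. ∎

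Choosing representatives of the levels, we define the *rescaled pieces*
$$(H^{s},y^{s}):=\varphi^{-j_s}(G^{s},x^{s}),\qquad 1\le s\le r.$$
The pair $(H^{s},y^{s})$ is defined over $\operatorname{gr}_{j_s}M$, and $y^{s}$ is free over $C$. For each $n$, a power of Frobenius is a quasi-isogeny between $G^{s}_n$ and $H^{s}_n$ matching $x^{s}_n$ with $y^{s}_n$.

**Theorem 5.2.** *Let $(P_n)$ be a generic sequence such that $\sigma(P_n)$ lies in an algebraic subgroup of codimension greater than $e$. Then there are simple factors $B,B'$ of $G$, and a positive infinite $j\in{}^*\mathbf Z$, such that $\varphi^jB$ is isogenous to $B'$ over $\mathbb K$.*

This is Theorem E, read in the ultrapower.

*Proof.* If $G^{r+1}\ne0$, then $G$ has a simple factor $B$ defined over $\Bbbk$. Each $B_n$ is defined over a finite field, so $\varphi^jB=B$ for a suitable positive infinite $j$. If $H^{s}$ and $H^{s'}$ have a common simple factor for some $s<s'$, take $j=j_{s'}-j_s$.

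Suppose that neither case occurs, and put $(H,y)=\prod_{s\le r}(H^{s},y^{s})$. Every homomorphism from $H$ to a simple abelian variety factors through one $H^{s}$, so $y$ is free over $C$. By the quasi-isogenies above, $y_n$ lies in a subgroup of codimension greater than $e$.

The field $L=M^\flat$ satisfies the assumptions of Theorem 4.5. With (4.1) and (5.1), that theorem gives $e+1\le e$, a contradiction. ∎

**Theorem 5.3.** *Theorem A holds.*

*Proof.* Otherwise, apply Theorem 5.2 to the constant family $A\times X$ with its tautological section. We get simple factors $B,B'$ of $A$ with $\varphi^jB$ isogenous to $B'$. Since $j$ is positive infinite, $\varphi^jK\subset C$. Hence $M(B')\subset K\cap C=k$, contrary to the assumption. ∎

The *defect* of a subvariety $Y\subset A$ is its codimension in the smallest algebraic subgroup containing it. A subvariety $Y\subset X$ is *optimal* if every strictly larger subvariety of $X$ has strictly larger defect.

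**Corollary 5.4.** *If $A$ is as in Theorem A, every subvariety $X\subset A$ has only finitely many optimal subvarieties.*

*Proof.* After translating by a torsion point and shrinking $A$, we may assume that $X$ lies in no proper algebraic subgroup. An optimal $Y\ne X$ of dimension $w$ then lies in a subgroup of codimension greater than $\dim X-w$.

Suppose that, for some $w$, these $Y$ are dense in $X$. Cut $X$ by $w$ hyperplanes generic over $K$. The points cut on the $Y$ are dense in the section, as one sees on the incidence variety. Each component of the section contains a point generic in $X$ over $K$, so it lies in no proper algebraic subgroup. This contradicts Theorem A over the larger field.

Thus all optimal $Y\neq X$ lie in finitely many proper subvarieties of $X$, in which they are again optimal. We conclude by induction on $\dim X$. ∎

### 5.2. Torsion points

For torsion points, the rescaled pieces may have common factors without harm. We deal with them through the submodularity of transcendence degree.

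**Proposition 5.5.** *Let $M\subset\mathbb K$ be algebraically closed of finite transcendence degree, containing $u_1,\dots,u_\delta$. Let $G$ be an ordinary abelian variety over $M$ with no nonzero factor defined over $\Bbbk$. Let $x\in G(M)$ generate $G$, and assume that every $x_n$ is torsion. Then*
$$\dim G\le\operatorname{trdeg}(M\Bbbk/\Bbbk)-\delta.$$

*Proof.* In Lemma 5.1, we have $G^{r+1}=0$. Let $A_1,\dots,A_m$ be the pairwise non-isogenous simple factors of $G$.

Put two simple abelian varieties in the same *class* if one is isogenous to the image of the other under some $\varphi^j$. For each class $\alpha$ containing some $A_i$, choose a member $B_\alpha$, and let $n_\alpha$ be the number of $A_i$ in $\alpha$. Each such $A_i$ is isogenous to $\varphi^{t_i}B_\alpha$. By Lemma 4.2, $t_i\in{}^*\mathbf Z/\mathbf Z$ is unique. Within one class, the $t_i$ are distinct.

*Step 1: recording the points.* Let $\beta$ run through representatives of the isogeny classes of simple factors of the $H^{s}$, with $\beta$ defined over $M(\beta)$. Put $N_\beta=\beta(D)_{\mathbf Q}/\beta(C)_{\mathbf Q}$ if $M(\beta)\subset C$, and $N_\beta=\beta(D)_{\mathbf Q}$ otherwise. This is a vector space over the division algebra $\operatorname{End}(\beta)_{\mathbf Q}$.

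For a family $Y=(Y_\beta)$ of finite-dimensional subspaces of the $N_\beta$, put
$$\operatorname{rk}Y=\sum_\beta\dim\beta\cdot\dim_{\operatorname{End}(\beta)_{\mathbf Q}}Y_\beta .$$
Let $Y_{s,\beta}$ be the image of $\operatorname{Hom}(H^{s},\beta)_{\mathbf Q}\,y^{s}$ in $N_\beta$. Freeness gives $\operatorname{rk}Y_s=\dim H^{s}$, so $\sum_s\operatorname{rk}Y_s=\dim G$. Moreover:

(a) *For $\beta$ in the class $\alpha$, at most $n_\alpha$ of the spaces $Y_{s,\beta}$ are nonzero.*

Indeed, if $Y_{s,\beta}\neq0$, then $\varphi^{j_s}\beta$ is isogenous to some $A_i$, and $i$ determines $s$.

*Step 2: recording the moduli.* A *symbol* is a pair $(\alpha,a)$, where $a$ is a level of $M(B_\alpha)$. Let $\mu_s$ be the set of symbols such that $j_s=a+t_i$ for some $A_i$ in $\alpha$. Since $\varphi^{t_i}M(B_\alpha)=M(A_i)\subset M$, every $a+t_i$ is a level of $M$. Hence:

(b) *Each symbol $(\alpha,a)$ belongs to exactly $n_\alpha$ of the sets $\mu_s$.*

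For the same reason, $\operatorname{gr}_aM(B_\alpha)\subset\operatorname{gr}_{j_s}M$ when $(\alpha,a)\in\mu_s$.

For a family $Y$ and a set of symbols $\mu$, let $L(Y,\mu)$ be the algebraically closed field generated by:

- $C$ and $u_1,\dots,u_\delta$;
- for each $\beta$ with $Y_\beta\ne0$, the field $M(\beta)$ and the points whose classes lie in $Y_\beta$;
- the fields $\operatorname{gr}_aM(B_\alpha)$, for $(\alpha,a)\in\mu$.

Put $d(Y,\mu)=\operatorname{trdeg}(L(Y,\mu)/C)-\delta$. The field $L(Y_s,\mu_s)$ is contained in the algebraic closure of $(\operatorname{gr}_{j_s}M)(u_1,\dots,u_\delta)$. Since $u_1,\dots,u_\delta\in\operatorname{gr}_0M$, (4.1) gives
$$\sum_sd(Y_s,\mu_s)\le\operatorname{trdeg}(M\Bbbk/\Bbbk)-\delta.\tag{5.2}$$

*Step 3: passing to a chain.* Suppose that two pairs $(Y,\mu)$ and $(Y',\mu')$ of our list are incomparable for inclusion. Replace them by $(Y+Y',\mu\cup\mu')$ and $(Y\cap Y',\mu\cap\mu')$.

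This preserves (a), (b) and the sum of the ranks. It does not increase the sum in (5.2), because the first new field is algebraic over the compositum of the old ones and the second lies in their intersection. It strictly increases $\sum_s(\operatorname{rk}Y_s+\#\mu_s)^2$, so the process stops. After reordering, we have a chain
$$(Y_1,\mu_1)\supset(Y_2,\mu_2)\supset\cdots .$$

If $Y_{s,\beta}\ne0$ with $\beta$ in $\alpha$, then $s\le n_\alpha$ by (a). By (b), $\mu_s$ contains every symbol $(\alpha,a)$. Therefore $L(Y_s,\mu_s)$ contains $M(B_\alpha)^\flat=M(\beta)^\flat$.

Each $Y_{s,\beta}$ lies in the span of the original spaces. So it has a basis represented by points that are ultraproducts of torsion points. For fixed $s$, these bases form a point, free over $C$, of a product of copies of the $\beta$ of dimension $\operatorname{rk}Y_s$. Theorem 4.5 gives $\operatorname{rk}Y_s\le d(Y_s,\mu_s)$. Summing over $s$ and using (5.2) proves the result. ∎

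**Theorem 5.6.** *Theorem B holds.*

*Proof.* Take a generic sequence of points at which $\sigma$ is torsion. Suppose that $G$ has a nonzero factor $G'$ defined over $\Bbbk$. We may take $G'$ to be defined over $M(G')\subset M\cap\Bbbk$. The image of $x$ in $G'$ is rational over $M$. It is also rational over $\Bbbk$, because torsion points of abelian varieties over $k$ are rational over $k$.

Since $M\cap\Bbbk$ is linearly disjoint from $K_0$ over $k$, a quotient of the family descends to $k$, which is excluded. Hence Proposition 5.5 applies, and (5.1) gives $g\le e$. ∎

### 5.3. Elliptic curves

*Proof of Corollary C.* Let $R_a,R_b$ be the two points on the generic Legendre curve. The point $R_a$ is defined over a quadratic extension of $K(\lambda)$ ramified at $\lambda=a$, a place of good reduction. Torsion points over $K(\lambda)_s$ have order prime to $p$, since the $j$-invariant is not a $p$-th power. They are therefore unramified at such places. So $R_a$ and $R_b$ are non-torsion. The Galois group changes their signs independently, so $(R_a,R_b)$ generates the square of the curve.

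If $a\in k$, then $R_a$ is torsion only for $\lambda\in k$, and then $R_b$ is not torsion. The same holds with $a,b$ exchanged. We may thus assume $a,b\notin k$.

If a quotient descended to $k$, some $mR_a+m'R_b$ with $(m,m')\ne(0,0)$ would be rational over $\overline{k(\lambda)}$. Changing signs, the same would hold for $2mR_a$ and $2m'R_b$, so $a\in k$ or $b\in k$. Theorem B therefore applies, with $\dim X=1$ and $g=2$. ∎

*Proof of Corollary D.* Suppose that the cardinality tends to infinity along a sequence of pairs. We may take them over a single field $K$. We obtain a pair $(E_i,\pi_i)$ over $\mathbb K$, defined over a field $M_0$ of finite transcendence degree $d$.

The ultraproduct of the sets of common images is uncountable. So, for any $N$, it contains points $z_1,\dots,z_N$ algebraically independent over $M_0$. Choose preimages $x_l\in E_1$ and $x_l'\in E_2$ of $z_l$. We apply Proposition 5.5 with $\delta=0$ and $N>d$.

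Suppose first that neither curve is defined over $\Bbbk$. Both are then ordinary. The curve $E_1\times_{\mathbf P^1}E_2$ is irreducible, since the covers are not isomorphic, and it supports an ample divisor of $E_1\times E_2$. So no nonzero homomorphism is constant on it. The $(x_l,x_l')$ are independent generic points of this curve, hence generate $(E_1\times E_2)^N$. We get $2N\le d+N$, a contradiction.

Suppose next that $E_1$ is defined over $\Bbbk$ and $E_2$ is not. In a suitable coordinate, $\pi_1$ is defined over $\Bbbk$, so the $z_l$ lie in $\mathbf P^1(\Bbbk)$. Using $(x_l')\in E_2^N$, we get $N\le d$, again a contradiction. The case with the indices exchanged is the same.

Finally, suppose that both curves are defined over $\Bbbk$. Each $\pi_i$ is defined over $\Bbbk$ in some coordinate. The change of coordinate sends three $\Bbbk$-points to $\Bbbk$-points, so it is defined over $\Bbbk$. This was excluded. ∎

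### 5.4. Curves in tori

**Theorem 5.7.** *Theorem F holds.*

*Proof.* We may assume $n\ge2$. Suppose that there are infinitely many such points. They define $P\in X(\mathbb K)$, generic over a field of definition $K_0=\overline{k(u_1,\dots,u_\delta)}$. The field $M=\overline{K_0(P)}$ has transcendence degree $\delta+1$. The logarithms in ${}^*\mathcal U$ of the coordinates of $P$ satisfy two independent ${}^*\mathbf Q_p$-linear relations.

For a finitely generated extension $E/C$, the group $E^\times/C^\times$ is free. By (2.1), the linear relations modulo $\mathcal V(C)$ between logarithms of elements of $D^\times$ are therefore spanned by their multiplicative relations modulo $C^\times$.

Suppose first that $P$ has coordinates in $D$. Let $\nu$ be the rank of the lattice of monomials whose value at $P$ lies in $C$. The field $M\cap C$ is independent of $K_0$, so it has transcendence degree at most $1$. The hypothesis then gives $\nu\le1$ and $\operatorname{trdeg}(MC/C)\le\delta+1-\nu$. Lemma 4.3 gives $2-\nu\le1-\nu$, a contradiction.

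Otherwise, $M$ has a negative level $j$. Then $M\subset D_j$ and $M\cap C_j=K_0$. After a monomial change of coordinates, $P=(y,\gamma)$, where $\gamma$ has coordinates in $K_0$ and no nontrivial monomial in $y$ lies in $K_0$. Put $z=\varphi^{-j}y$. Its coordinates lie in $D$, and $\operatorname{trdeg}(C(z)/C)=1$. Since $\log z=p^{-j}\log y$ in ${}^*\mathcal U$, the logarithms of $(z,\gamma)$ still satisfy two independent relations.

Let $\nu$ be the rank of the lattice of exponents $(a,b)$ with $z^a\gamma^b\in C$. A nonzero element of it has $b\ne0$, by the choice of $y$. It has $a\ne0$, by the hypothesis and the equality $K_0\cap C=k$.

If $\nu\ge2$, two independent monomials in $\gamma$ are algebraic over $C(z)$. They are then algebraically dependent over $C$, hence over $k$, contrary to the hypothesis. So $\nu\le1$. If $\nu=1$, then $z$ is algebraic over $CK_0$. In both cases,
$$\operatorname{trdeg}(CK_0(z)/C)\le\delta+1-\nu .$$
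Lemma 4.3 again gives $2-\nu\le1-\nu$, a contradiction. ∎
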